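\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\def\KL{\mathrm{KL}}
\def\ee{\mathsf{e}}

\begin{document}

\title{Entropy, percolation and local algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Entropy inequalities give necessary conditions for a process on the regular tree to be a weak limit of factors of IID. We find a condition that is necessary and sufficient: after any positive fraction of the edges is deleted at random, the distant labels on the two sides of an edge have vanishing mutual information. The proof also gives a complete system of entropy inequalities for such limits.

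As an application, the best value that local algorithms can reach on regular graphs of large girth is computable for every local objective. In particular, this holds for the maximum density of factor-of-IID independent sets.
\end{abstract}

\maketitle

\section{Introduction}

Many of the known limitations of local algorithms on regular graphs come from entropy inequalities \cite{BS,Bowen,RV}, a method that goes back to Bollob\'as \cite{Bo}. Cs\'oka, Harangi and Vir\'ag \cite{CHV} derived such inequalities from expansion by revealing the random seeds one at a time. They raised the possibility that this approach, suitably optimized, gives the exact bound for factor-of-IID independent sets.

That would require a converse: a way to build an algorithm from the absence of an entropy obstruction. In this paper we prove one. It applies to all finite-valued processes on the regular tree, and it shows that the inequalities obtained by revealing seeds, organized into a hierarchy, are complete.

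\subsection{The setup}
Let $T=T_d$ be the $d$-regular tree, $d\ge3$. By a \emph{process} we mean a random labeling of $T$ whose law is invariant under all automorphisms. Throughout, $X$ is a process that labels the vertices by elements of a finite set $\Sigma$. A \emph{factor of IID} is an equivariant measurable function of independent uniform seeds on the vertices. It is a \emph{block factor} if each label depends only on the seeds within a bounded distance. Following \cite{BS}, we call $X$ \emph{local} if it is a weak limit of factors of IID or, equivalently, of block factors. Local processes describe the statistics that constant-round randomized algorithms can approach on $d$-regular graphs of large girth.

\subsection{The characterization}
Keep each edge of $T$ with probability $t$, independently of each other and of $X$. Call the kept edges \emph{open}. Fix an edge $uv$ and delete it. Let $L^r$ consist of the labels in the open cluster of $u$ at distance at least $r$ from $u$, and define $R^r$ in the same way for $v$. Set
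\[ I_t(r)=I\big(L^r;R^r \,\big|\, \text{the set of open edges}\big). \]

\begin{introthm}\label{thm:main}
The process $X$ is local if and only if $\lim_{r\to\infty}I_t(r)=0$ for every $t<1$.
\end{introthm}

The condition is a relative of the weak Bernoulli property of Friedman and Ornstein \cite{FO}. Percolation cannot be left out: the invariant perfect matching is a factor of IID, although it is determined by its values outside any ball \cite{Ly}.

To our knowledge, no characterization of local processes was known. The necessary conditions include correlation bounds \cite{BSV} and entropy inequalities. The sufficient ones concern special classes, such as Markov chains satisfying a Dobrushin condition \cite{BS}. For the free Ising model our condition reads $(d-1)\tanh^2\beta\le1$, by \cite{EKPS}. After the work of Nam, Sly and Zhang \cite{NSZ}, this was recently shown to be the threshold even for genuine factors \cite{OAI}. Theorem~\ref{thm:main} needs no Markov property. It concerns weak limits only, so it does not decide Lyons' question \cite{Ly} whether a trivial tail implies being a factor of IID.

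\subsection{A complete system of inequalities}
Revealing the seeds of a block factor gradually produces a continuous filtration. Along it, the entropy of a star drops at least $d/2$ times as fast as that of an edge. We call an abstract filtration with these properties a \emph{tower}; see Definition~\ref{def:tower}.

\begin{introthm}\label{thm:comp}
A process is local if and only if it has a tower. Moreover, there is an algorithm that takes $d$, $\Sigma$, a rational $\eps>0$ and a rational-valued function $\varphi$ of the labels in a ball, and outputs a block factor $X$ such that
\[ \E\varphi(X)\ge\sup\{\E\varphi(X') : X'\text{ is a factor of IID}\}-\eps . \]
\end{introthm}

Searching through block factors gives lower bounds converging to the supremum. The content of the second statement is that entropy inequalities give upper bounds converging to it as well. We make no claim about the running time.

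\subsection{Proof method}
We show that local processes have towers, that towers force $I_t(r)\to0$, and that this decay implies locality.

The middle implication is the main one. The information coming from infinity is a fixed point of belief propagation. We measure its size by the mutual information between the two sides of an edge, conditionally on the part of the tower revealed so far. This size is zero at the end of the tower, and it cannot jump to zero. On the other hand, we show that it is never small and positive, with a gap that does not depend on the number of states. So it was zero from the start.

Playing continuity against a gap is the idea of the overlap gap method \cite{GS,RV,HS}. The Bethe functional comes from statistical physics \cite{MM}, and its monotonicity along belief propagation is familiar from coding theory \cite{KYMP}.

For the last implication we sample labels on an auxiliary forest and rewire it into the given tree, repairing the labels near each changed edge. Markov approximations, as in \cite{Bowen,BBS}, keep the repairs local. Repairing a sample edge by edge goes back to Efthymiou \cite{Ef}; see \cite{GZ} for a recent result on sampling colorings down to non-reconstruction.

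\subsection{Applications}
Let $\alpha_d$ be the supremum of the densities of factor-of-IID independent sets in $T_d$. It is known that $\alpha_d\sim(\log d)/d$ as $d\to\infty$ \cite{RV}.

\begin{introcor}\label{cor}
The number $\alpha_d$ is computable, uniformly in $d$. So is a radius at which a block factor reaches density $\alpha_d-\eps$.
\end{introcor}

This confirms the hope expressed in \cite{CHV} for the full hierarchy. We do not claim that the bound with two uncertainty functions proposed there is optimal.

\subsection*{Outline of the paper}
Section~\ref{sec:tower} introduces towers and Section~\ref{sec:bethe} the Bethe functional. Sections~\ref{sec:nec} and~\ref{sec:suf} prove the two directions of Theorem~\ref{thm:main}. Section~\ref{sec:appl} deals with computability. The Appendix contains the facts about mutual information that we need. The letter $C$ denotes constants that may change from line to line.

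\section{Towers}\label{sec:tower}

For a directed edge $e=(u,v)$ write $\bar e=(v,u)$. The \emph{branch} of $e$ is the component of $u$ in $T-uv$, and \emph{depth} in it is distance from $u$. The \emph{children} of $e$ are the edges $(w,u)$ with $w\ne v$.

\subsection{Revealing seeds}
Let $Y$ be a finite-valued labeling of the vertices and the directed edges. Let $Y_{\rm star}$ consist of its values on a vertex and on the $2d$ directed edges at that vertex, and let $Y_{\rm edge}=(Y_e,Y_{\bar e})$. For an invariant $\sigma$-algebra $\G$ put
\[ F(Y\mid\G)=H(Y_{\rm star}\mid\G)-\frac d2\,H(Y_{\rm edge}\mid\G). \]
The next lemma is the argument of \cite{CHV}.

\begin{lemma}\label{lem:seeds}
Let $Y$ be a block factor of the seeds $Z_u$. Let $N_u$ be a fixed function of $Z_u$, and let $N'_u$ be a fixed function of $N_u$. Then $F(Y\mid N')\ge F(Y\mid N)$. In particular, $F(Y)\ge0$.
\end{lemma}

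\begin{proof}
Order the vertices by independent uniform variables. For a star or an edge $S$ let
\[ h(u,S)=I\big(Y_S;N_u\mid N',\text{ the order, and the $N_w$ preceding } N_u\big). \]
This is increasing in $S$ and vanishes when $u$ is far from $S$. Its sum over $u$ is $H(Y_S\mid N')-H(Y_S\mid N)$. For fixed $u$, assign each edge to its endpoint farther from $u$. This assignment is injective, so the sum of $h(u,\cdot)$ over stars is at least its sum over edges. The Mass-Transport Principle finishes the proof.
\end{proof}

\subsection{The hierarchy}
A \emph{port numbering} numbers the edges leaving each vertex by $1,\dots,d$. It gives every vertex an address as seen from any other vertex, so any function of the labels around a vertex or an edge defines a factor.

\begin{definition}\label{def:tower}
A \emph{tower} over $X$ is a process $\Xi$ containing $X$ and a port numbering, together with increasing $\sigma$-algebras $\F_s$, $0\le s\le1$, each generated by a factor of $\Xi$. Let $U$ be IID uniform edge \emph{weights} independent of $\Xi$, and put $\G_s=\F_s\vee\sigma(U)$. We require the following.
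\begin{itemize}
\item[(T1)] $\F_0$ contains the ports and is independent of $X$, and $\F_1=\sigma(\Xi)$. For every bounded $g$, the map $s\mapsto\E[g\mid\F_s]$ is continuous in $L^2$.
\item[(T2)] For every finite-valued factor $Y$ of $(\Xi,U)$ we have $F(Y)\ge0$, and $F(Y\mid\G_s)$ is non-increasing in $s$.
\end{itemize}
\end{definition}

Note that $F(Y\mid\G_s)\ge F(Y\mid\G_1)=0$.

\begin{proposition}\label{prop:tower}
There is a compact set $\mathcal K$ of laws of towers, defined by a computable list of closed conditions, such that every local process has a tower in $\mathcal K$.
\end{proposition}

\begin{proof}
The process $\Xi$ will consist of $X$, the ports, and $[0,1]$-valued vertex processes $M^{i,s}$, where $i\ge1$ and $s\in[0,1]$ is rational. Each $M^{i,s}$ is recorded by its binary digits. Let $D_n$ be the set of multiples of $(n!)^{-2}$ in $[0,1]$. Say that $M^{i,s}$ is born at the first stage $n\ge i$ with $s\in D_n$. List the indicators $g_1,g_2,\dots$ of all cylinder events, read from a vertex through the ports, so that $g_n$ involves only $X$, the ports and processes born before stage $n$. Let $\F_s$ be generated by the ports and the digits of the $M^{i,s'}$ with $s'\le s$. Let $\mathcal K$ consist of the invariant laws such that
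\begin{itemize}
\item[(a)] $X$ is independent of $\F_0$, $M^{i,1}=g_i$, and $\E[(g_i-M^{i,s})g_j]=0$ whenever $g_j$ involves only generators of $\F_s$;
\item[(b)] $\sum_{i\le n}\E(M^{i,s}-M^{i,s'})^2\le1/n$ for consecutive $s,s'\in D_n$;
\item[(c)] (T2) holds at rational times for all $Y$ that depend on finitely many digits of $\Xi$ and $U$.
\end{itemize}
By (a) we have $M^{i,s}=\E[g_i\mid\F_s]$. Hence the conditional entropies in (c) are expectations of explicit continuous functions, and all the conditions are closed. Conditions (a) and (b) give (T1), and (c) gives (T2) by approximation.

Since $\mathcal K$ is compact, it remains to construct a tower in $\mathcal K$ over a block factor $X$. Give each seed an independent uniform arrival time, and generate the ports from further seeds. Let $\mathcal S_a$ be generated by these further seeds and by the seeds that arrive by time $a$, with their arrival times. We put $M^{i,s}=\E[g_i\mid\mathcal S_{a(s)}]$, where $a(0)=0$, $a(1)=1$, and $a(\cdot)$ is chosen in stages. At stage $n$, the continuous increasing function $a\mapsto\sum_{i\le n}\|\E[g_i\mid\mathcal S_a]\|_2^2$ takes values in $[0,n]$. Divide each existing time interval into $n^2$ parts on which it grows equally. Then (a) and (b) hold. All the processes are block factors, so (c) follows from Lemma~\ref{lem:seeds}.
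\end{proof}

\subsection{Small sets}
In a tower, sparse sets of edges have average degree at most about $2$. We use this in the form of a fractional orientation.

\begin{lemma}\label{lem:small}
For every $\eps>0$ there is $\kappa>0$ with the following property. If an edge set $K$ is a factor of $(\Xi,U)$ and $\P(e\in K)\le\kappa$, then there is a factor $\lambda_e\ge0$ such that $\lambda_e+\lambda_{\bar e}=\mathbf 1\{e\in K\}$ and
\[ o_u:=\sum_{e\text{ leaving }u}\lambda_e\le1+\eps . \]
\end{lemma}

\begin{proof}
Let $K'\subset K$ be a factor with edge density $x>0$, and let $y\in[x,dx]$ be the probability that a vertex meets $K'$. For the indicator of $K'$, the inequality $F\ge0$ gives $\frac d2x\log\frac1x\le y(\log\frac1x+C)$. Thus $\frac d2x\le(1+\eps)y$ if $\kappa$ is small.

By weak compactness we may choose $\lambda$ to minimize $\E o_u^2$. Then $\lambda_{(u,v)}>0$ implies $o_u\le o_v$. Let $S=\{u:o_u>1+\eps\}$, and let $K'$ consist of the edges of $K$ inside $S$. If $S$ had positive density, then $\frac d2x=\E[o_u;u\in S]>(1+\eps)y$, a contradiction.
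\end{proof}

\section{The Bethe functional}\label{sec:bethe}

Fix a tower and an \emph{environment} $\G=\G_s$. In this section and the next, all entropies and mutual informations are conditional on the environment. An edge $e$ is \emph{$t$-open} if $U_e\le t$.

\subsection{Fields}
A \emph{field} $A$ is a factor that gives each directed edge a value in a standard Borel space. We write $A'\preceq A$ if $A'_e$ is determined by $A_e$ and $\G$. Let $(\beta A)_e$ be the list of the values of $A$ on the children of $e$. Let $\beta_tA$ be equal to $\beta A$ on $t$-open edges and blank on the other edges. We call $A$ \emph{$t$-saturated} if it is blank off the $t$-open edges and $\beta_tA\preceq A$.

With $e_1,\dots,e_d$ the edges entering a vertex $v$, define
\[ V(A)=\sum_{i=1}^dI(A_{e_i};A_{e_1},\dots,A_{e_{i-1}}),\qquad E(A)=I(A_e;A_{\bar e}),\qquad B(A)=V(A)-\frac d2E(A). \]
The total correlation $V$ does not depend on the order of the edges, and $V\le dE$ for saturated fields. For $A'\preceq A$ put
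\[ \ell(A,A')=I(A_e;A_{\bar e}\mid A'_e,A'_{\bar e}). \]
We also use \emph{labelled} versions $\beta^X$, $V^X$, $B^X$. In these, the label $X_u$ is added to the list at $e=(u,v)$, and $X_v$ is added as a first variable in the total correlation.

\begin{lemma}\label{lem:key}
Let $A'\preceq A$, with $V(A)$ and $E(A)$ finite.
\begin{itemize}
\item[(i)] If $A\preceq\beta A'$, then $B(A)-B(A')\ge\frac d2\ell(A,A')$.
\item[(ii)] If $A$ is $t$-saturated, then $B(A)-B(A')\le\frac d2\ell(A,A')$. If also $\beta_tA\preceq A'$, then $B(A)\le B(A')$.
\end{itemize}
The same holds for the labelled versions.
\end{lemma}

\begin{proof}
Put $\Delta(A'')=I(A_e;A''_{\bar e}\mid A'_e)$, which is increasing in $A''$. By the chain rule,
\[ E(A)-E(A')=\Delta(A)+\Delta(A'),\qquad \ell(A,A')=\Delta(A)-\Delta(A'). \]
Replace $A$ by $A'$ on the $d$ entering edges, one at a time. Each replacement lowers $V$ by an amount between $\Delta(\beta A')$ and $\Delta(\beta A)$. In (i) we have $\Delta(\beta A')\ge\Delta(A)$. In (ii) only open edges contribute, so $\Delta(\beta A)=\Delta(\beta_tA)$. This is at most $\Delta(A)$, and at most $\Delta(A')$ under the extra hypothesis.
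\end{proof}

Suppose that $A$ is finite-valued. Splitting the star into its entering and leaving values gives
\begin{equation}\label{eq:F}
0\le F(A\mid\G)\le-B(A)+d\,H\big(A_e\mid(\beta A)_e\big).
\end{equation}
In the same way, $F((X,A)\mid\G)=H(X_v)-B^X(A)$ whenever $A\preceq\beta^XA$.

\subsection{Long-range information is small}
Let $\Gamma^k_e$ consist of the labels at depth less than $k$ in the branch of $e$. Put $\xi^k=(\Gamma^k_e,\Gamma^k_{\bar e})$ and
\[ F_k=H(X_v)-B^X(\Gamma^k)=F((X,\Gamma^k)\mid\G)\ge0 . \]
By Lemma~\ref{lem:key}(i), $F_k$ decreases to a limit $f\ge0$, a relative form of Bowen's $f$-invariant.

\begin{lemma}\label{lem:tight}
For $t<1$ and $k\ge0$ we have $I(L^0;R^0\mid\xi^k)\le\dfrac{2(F_k-f)}{d(1-t)}$.
\end{lemma}

\begin{proof}
Put $A^0=\Gamma^k$ and $A^{j+1}=\beta^X\tilde A^j$, where $\tilde A^j$ equals $A^j$ on $t$-open edges and $\Gamma^k$ on the others. Consider the increasing sequence
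\[ \Gamma^k=\tilde A^0,\ \tilde A^1,\ \dots,\ \tilde A^j,\ A^j,\ (A^j,\Gamma^{k+1}),\ \dots,\ (A^j,\Gamma^{k+j}). \]
Its last term is equivalent to $\Gamma^{k+j}$, and each term is determined by $\beta^X$ of the previous one. Lemma~\ref{lem:key}(i) gives $\frac d2\ell(A^j,\tilde A^j)\le F_k-f$. Since $A^j_e$ and $A^j_{\bar e}$ do not involve $U_e$, we have $\ell(A^j,\tilde A^j)=(1-t)I(A^j_e;A^j_{\bar e}\mid\xi^k)$. Finally, $A^j_e$ contains the labels of the open cluster at depth less than $j$. Let $j\to\infty$.
\end{proof}

Let $\Gamma_t$ be the field that shows, on a $t$-open edge, all labels of the open cluster in its branch, and is blank on the other edges. It is $t$-saturated in both senses. The case $k=0$ of the lemma shows that $E(\Gamma_t)<\infty$ for $t<1$.

\subsection{Saturated fields}
The entropy term in \eqref{eq:F} can be removed for saturated fields, even if they take infinitely many values.

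\begin{lemma}\label{lem:neg}
If $A$ is $t$-saturated and $E(A)<\infty$, then $B(A)\le0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Apply Lemma~\ref{lem:diag} to $(A_e,A_{\bar e})$ to get a finite-valued function $\tau$ and a number $\delta$. Fix a cubic grid whose cells have squared diameter at most $\delta$, and a small $\eta>0$.

Starting with $A^0=A$, we define fields inductively. Let $m^j_e$ be the conditional law of $\tau(A_e)$ given $A^j_e$ and $\G$. By averaging, we can translate the grid so that $m^j_e$ is within $\eta$ of a cell boundary with probability at most $C\eta$. Here $C$ does not depend on $j$ or $\eta$. On open edges let $Y^j_e$ be the cell containing $m^j_e$. Let $\bar Y^j_e$ list the values of $Y^j$ on $e$ and on all its descendants joined to it by open edges. Both fields are blank on the other edges. Put $A^{j+1}=\beta_t\bar Y^j$. Then
\[ A^0\succeq\bar Y^0\succeq A^1\succeq\bar Y^1\succeq\cdots \]
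are $t$-saturated.

Cells are convex, so the conditional law of $\tau(A_e)$ stays in its cell in the step from $A^j$ to $\bar Y^j$. By Lemmas~\ref{lem:key}(ii) and~\ref{lem:diag}, these steps lower $B$ by at most $d\eps/2$ in total. The other steps do not lower $B$. Hence $B(A)\le B(\bar Y^j)+d\eps/2$ for all $j$.

Apply \eqref{eq:F} to $\bar Y^j$ truncated at a finite depth, and let the depth tend to infinity. We get $B(\bar Y^j)\le d\,H(Y^j_e\mid A^{j+1}_e)$. Now $m^j_e$ is a reverse martingale, so $m^j_e-m^{j+1}_e\to0$. For large $j$ the cell $Y^j_e$ can therefore be guessed from $m^{j+1}_e$ with error probability at most $2C\eta$. The number of cells is bounded, so Fano's inequality makes this entropy as small as we like.
\end{proof}

\section{Towers force decay}\label{sec:nec}

\subsection{Small fields are fragile}
Given $t$ and $\rho<1$, take an independent percolation with parameter $\rho^2$ and add it to the environment. Let $\beta_*$ be $\beta_t$ followed by blanking the edges that this percolation removes.

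\begin{lemma}\label{lem:fragile}
For all $\rho<1$ and $\eps>0$ there is $\delta=\delta(d,\rho,\eps)>0$ such that every $t$-saturated field with $E(A)\le\delta$ satisfies $E(\beta_*^nA)\le\eps E(A)$ for large $n$.
\end{lemma}

A small mutual information can come from rare environments, from rare large likelihood ratios, or from weak dependence. The first two live on sparse sets, which are almost unions of paths, and percolation cuts these. The third is handled by an orthogonal decomposition.

\begin{proof}
Write $\ee=E(A)$. The percolation is the intersection of two independent ones, $\omega'$ and $\omega''$, each with parameter $\rho$. Let $\beta'$ use only $\omega'$, and put $A^m=(\beta')^mA$. These fields decrease with $m$. For a field $A'$, let $a(A')$ be the mutual information of $A'_e$ and $A'_{\bar e}$ in the given environment. It is a random variable with mean $E(A')$. Let $i(A')$ be their information density, as defined in the Appendix.

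\smallskip\noindent\emph{Step 1: flows on sparse sets.}
Suppose that $\alpha_e=\alpha_{\bar e}$, $y^m_e$ and $\eta^m_e$ are nonnegative integrable factors of $(\Xi,U)$ with
\begin{equation}\label{eq:flow}
y^m_e\le\alpha_e+\eta^m_e,\qquad y^{m+1}_e\le\rho\sum_{f\text{ child of }e}y^m_f+\eta^m_e .
\end{equation}
Given $\theta_0>0$ and an integer $N\ge2$, choose $\theta\in[\theta_0,\theta_0N^N]$ with $\E[\alpha_e;\theta/N<\alpha_e\le\theta]\le\E\alpha_e/N$. Let $K=\{e:\alpha_e>\theta\}$, and let $K^+$ be the set of edges that meet $K$. Since $\P(e\in K^+)\le2d\,\E\alpha_e/\theta$, we have
\[ \E[\alpha_e;e\in K^+\setminus K]\le(2d+1)\,\E\alpha_e/N . \]
If $\E\alpha_e/\theta_0$ is small enough, Lemma~\ref{lem:small} orients $K$ with $o_u\le1+1/N$.

The edges that have $f=(w,u)$ as a child have total $\lambda$-weight $o_u-\lambda_{\bar f}$. This is at most $\lambda_f+1/N$ for $f\in K$, at most $2$ for $f\in K^+$, and zero otherwise. So \eqref{eq:flow} and invariance give
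\[ \E[\lambda_ey^{m+1}_e]\le\rho\,\E[\lambda_ey^m_e]+C\,\E\alpha_e/N+C\,\E[\eta^m_e;e\in K^+]. \]
Consequently, with $C=C(d,\rho)$,
\begin{equation}\label{eq:flow2}
\limsup_m\E[\lambda_ey^m_e]\le C\Big(\E\alpha_e/N+\sup_m\E[\eta^m_e;e\in K^+]\Big).
\end{equation}

\smallskip\noindent\emph{Step 2: removing the strong dependence.}
Let $\eps',\gamma>0$. We claim that if $\ee$ is small enough and $m$ is large, then
\begin{align}
\E[a(A^m);\,a(A^m)>\gamma]&\le\eps'\ee,\label{eq:S1}\\
\E[i(A^m);\,i(A^m)>\log\Theta]&\le\eps'\ee,\label{eq:S2}
\end{align}
where $\Theta\ge3$ depends only on $d$, $\rho$ and $\eps'$.

For \eqref{eq:S1} take $\alpha=a(A)$. Let $y^m_e$ be the mutual information of $A^m_e$ and $A_{\bar e}$ in the given environment, averaged over $\omega'$. If $e$ is open and $f$ is an open child, then saturation shows that $A_{\bar f}$ determines $A_{\bar e}$ and the values of $A^m$ on the other children. The chain rule over the children therefore gives \eqref{eq:flow} with $\eta=0$. The factor $\rho$ is the probability that $\omega'$ keeps $e$. Now $a(A^m)$ is at most $\alpha$, and its average over $\omega'$ is at most both $y^m_e$ and $y^m_{\bar e}$. So
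\[ \E[a(A^m);a(A^m)>\theta]\le2\,\E[\lambda_ey^m_e]. \]
Use \eqref{eq:flow2} with $N$ large and $\theta_0=\gamma N^{-N}$.

For \eqref{eq:S2} take $\alpha=(i(A)-1)_+$, so that $\E\alpha_e\le C\ee$ by \eqref{eq:tails}. Let $y^m_e$ be the positive part of $i(A^m_e;A_{\bar e})$, averaged over $\omega'$. We repeat the preceding argument with information densities. The chain rule is still an identity. Each use of monotonicity now discards an information density whose mean is at most $\ee$, at the cost of its negative part. By \eqref{eq:tails}, all the inequalities hold up to errors $\eta$ with
\[ \E(\eta-u)_+\le Ce^{-u/C}\ee\qquad(u\ge C). \]
Hence $\E[\eta;e\in K^+]\le C(u/\theta_0+e^{-u/C})\ee$, and
\[ \E[i(A^m);i(A^m)>2\theta]\le2\,\E[\lambda_ey^m_e]+\E[\eta;e\in K]+2\,\E[\eta;\eta>\theta]. \]
Choose $u$, $\theta_0$ and $N$ large, and put $\log\Theta=2\theta_0N^N$.

\smallskip\noindent\emph{Step 3: weak dependence.}
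Let $A'=A^m$, and fix an integer $h$ and the environment, including $\omega'$. Consider the $h$-th generation descendants $b$ of $e$ and $\bar e$ that are joined to them by paths that are $t$-open and kept by $\omega'$. Their number $n$ is at most $2(d-1)^h$. Put $x=(A'_b)_b$. On $e$ and $\bar e$, the field $\beta_*^hA'$ shows only the coordinates $x_J$ in a random set $J$. This set is determined by $\omega''$ and contains each $b$ with probability at most $p=\rho^h$.

Let $P$ be the product of the laws of the two sides of $x$. Let $Q$ be the product of the laws of all its coordinates. Let $\bar a$ be the sum of $a(A')$ over $e$ and the edges $b$. Saturation gives $\KL(P\|Q)\le\bar a$, and $\E\bar a\le C_h\ee$. Write $P_J$ and $Q_J$ for conditional expectations given $x_J$. Norms are in $L^2(P)$ unless indicated.

The true law of $x$ is $(1+w)P$. With $W=e^{i(A')}$, we have $w=w^\flat+w^\sharp$. The two terms are the conditional expectations given $x$ of $(W-1)\mathbf 1\{W\le\Theta\}$ and $(W-1)\mathbf 1\{W>\Theta\}$, with the two sides made independent. By \eqref{eq:phi} and Jensen's inequality,
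\[ |w^\flat|\le\Theta,\qquad \|w^\flat\|^2\le2\Theta\,a(A'),\qquad |\E_Pw^\flat|\le C\bar a . \]
For the same reasons, the mutual information between the two sides of $x_J$ satisfies
\begin{equation}\label{eq:split}
\E_P\phi(P_Jw)\le2\|P_Jw^\flat\|^2+2\,\E_P\phi(w^\sharp).
\end{equation}
Averaged over the environment, $\E_P\phi(w^\sharp)$ is at most the left side of \eqref{eq:S2}. We claim that for fixed $h$ and $\Theta$, uniformly as $\bar a\to0$,
\begin{equation}\label{eq:spec}
\E_J\|P_Jw^\flat\|^2\le Cp\,\|w^\flat\|^2+o(\bar a),
\end{equation}
with an absolute constant $C$.

Let $\Lambda=dP/dQ$. For a small $c>0$ and a large $N$, define
\[ \Omega=\{|w^\flat|>N\sqrt{\bar a}\},\qquad \Omega'=\{c\le Q_J\Lambda\le1/c\text{ for all subsets }J\}. \]
Split $w^\flat=w_1+w_2+w_3$ into its parts on $\Omega^c$, $\Omega\cap\Omega'$ and $\Omega\setminus\Omega'$. By \eqref{eq:tails},
\[ \|w_3\|^2\le C\,\Theta^22^n\,\bar a/\log(1/c). \]

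Next, $Q(\Omega\cap\Omega')\le2\Theta/(cN^2)=:\kappa^n$. Order the coordinates, and let $p_b$ be the $Q$-probability of $\Omega\cap\Omega'$ given the first $b$ of them. The sets
\[ S_b=\{p_{b-1}\le\kappa^{n-b+1},\ p_b\ge\kappa^{n-b}\},\qquad 1\le b\le n, \]
cover $\Omega\cap\Omega'$. By Markov's inequality, $S_b$ has $Q$-probability at most $\kappa$ given all the coordinates other than $b$. So $P_J\mathbf 1_{S_b\cap\Omega'}\le\kappa/c^2$ when $b\notin J$. Write $w_2=\sum_bw_{2,b}$, with disjoint supports contained in the sets $S_b$. Cauchy--Schwarz gives $\|P_Jw_{2,b}\|^2\le\kappa c^{-2}\|w_{2,b}\|^2$ for $b\notin J$. Therefore
\[ \E_J\|P_Jw_2\|^2\le(2p+2n\kappa c^{-2})\|w_2\|^2 . \]

Finally, $|w_1|\le N\sqrt{\bar a}$, and $P$ and $Q$ are within total variation $\sqrt{\bar a}$. Since conditional expectation minimizes squared error, $\|P_Jw_1\|^2=\|Q_Jw_1\|_{L^2(Q)}^2+O(N^2\bar a^{3/2})$. The Hoeffding decomposition for the product measure $Q$ gives
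\[ \E_J\|Q_Jw_1\|^2_{L^2(Q)}\le p\|w_1\|^2_{L^2(Q)}+(\E_Qw_1)^2, \]
and $|\E_Qw_1|\le2\Theta\sqrt{\bar a}/N+O(N\bar a)$. Choosing $c$ small, then $N$ large, then $\bar a$ small proves \eqref{eq:spec}.

It remains to fix the constants. Take $\Theta$ from \eqref{eq:S2} with $\eps'=\eps$, and then $h$ with $\rho^h\Theta\le\eps$. Choose $\gamma$ so that the error in \eqref{eq:spec} is at most $\eps\bar a/C_h$ when all terms of $\bar a$ are at most $\gamma$. In the other environments we bound the mutual information by the largest term of $\bar a$. By \eqref{eq:S1} with $\eps'=\eps/C_h$, these contribute at most $C\eps\ee$. Now \eqref{eq:split} gives $E(\beta_*^hA^m)\le C\eps\ee$. Since $\beta_*^{h+m}A\preceq\beta_*^hA^m$, rescaling $\eps$ proves the lemma.
\end{proof}

\subsection{The gap}
Fix $t<1$. The field $\beta_t^r\Gamma_t$ shows the labels $L^r$ on an open edge. Let $\mathcal T$ be a field that generates, together with $\G_0$, the tail
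\[ \bigcap_r\sigma\big((\beta_t^r\Gamma_t)_e,\G_0\big). \]
By Lemmas~\ref{lem:tight} and~\ref{lem:tail}, $\mathcal T$ and $\beta_t\mathcal T$ determine each other given $\G_0$, and hence given any $\G_s$. Write $\ee(s)$ for $E(\mathcal T)$ in the environment $\G_s$. Since $X$ is independent of $\G_0$, the same lemmas give
\[ \ee(0)=t\lim_{r\to\infty}I_t(r). \]

\begin{proposition}\label{prop:gap}
There is $\delta'=\delta'(d,t)>0$ such that $\ee(s)\notin(0,\delta')$ for all $s$.
\end{proposition}

\begin{proof}
Fix $t<t_1<t_2<1$. The fields $\beta_{t_1}^j\mathcal T$ increase to a field $A$ equivalent to $\beta_{t_1}A$. The fields $\beta_{t_2}^jA$ increase to a $t_2$-saturated field $A^+\preceq\Gamma_{t_2}$. Lemma~\ref{lem:key}(i) applies to every step of both sequences.

The step from $A$ to $\beta_{t_2}A$ reveals $\beta A$ on the edges with $t_1<U_e\le t_2$, so it has $\ell\ge(t_2-t_1)E(A)$. Together with Lemma~\ref{lem:neg}, this gives
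\[ 0\ge B(A^+)\ge B(\mathcal T)+\frac d2(t_2-t_1)E(A)\ge-\frac d2\ee(s)+\frac d2(t_2-t_1)E(A). \]
Thus $E(A)\le\ee(s)/(t_2-t_1)$.

Apply Lemma~\ref{lem:fragile} to $A$ at level $t_1$, with $\rho^2=t/t_1$ and $\eps=(t_2-t_1)/2$. If $\ee(s)$ is small, then $E(\beta_*^nA)\le\ee(s)/2$ for large $n$. The value $A_b$ involves the weights only through the branch of $b$ and whether $b$ is $t_1$-open. So thinning the first $n$ generations independently has the same effect as lowering their level to $t$. Hence
\[ E(\beta_*^nA)=E(\beta_t^nA)\ge E(\beta_t^n\mathcal T)=\ee(s), \]
and $\ee(s)=0$.
\end{proof}

\begin{theorem}\label{thm:nec}
If $X$ has a tower, then $I_t(r)\to0$ for every $t<1$.
\end{theorem}

\begin{proof}
By (T1), conditional entropies of finite-valued variables are continuous in $s$. So $\ee(s)$ is a supremum of continuous functions, and its zero set is closed. This set contains $1$. Let $s^*$ be its minimum, and suppose that $s^*>0$.

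Showing the dependence on $s$, the chain rule gives
\[ \ee(s)=I(\mathcal T_e;\mathcal T_{\bar e}\mid\xi^k,\G_s)+\big[I(\mathcal T_e;\xi^k\mid\G_s)-I(\mathcal T_e;\xi^k\mid\mathcal T_{\bar e},\G_s)\big]. \]
As $s\uparrow s^*$, the bracket converges to its value at $s^*$ by martingale convergence. That value is at most $\ee(s^*)=0$. By Lemma~\ref{lem:tight}, the first term is at most $C(F_k(s)-f(s))$, and (T2) gives $f(s)\ge f(s^*)$. Hence
\[ \limsup_{s\uparrow s^*}\ee(s)\le C\big(F_k(s^*)-f(s^*)\big), \]
which tends to $0$ as $k\to\infty$. By Proposition~\ref{prop:gap}, $\ee$ vanishes slightly before $s^*$, a contradiction. So $\ee(0)=0$.
\end{proof}

\section{Decay implies locality}\label{sec:suf}

Assume now that $I_t(r)\to0$ for all $t<1$. Only finitely many labels have depth less than $r$, so $I_t:=I_t(0)$ is finite. In this section the environment consists of independent ports and weights. We use Lemma~\ref{lem:key}, whose proof does not need a tower.

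\subsection{Choosing the percolation parameter}
Put $\psi(t)=B^X(\Gamma_t)$.

\begin{lemma}\label{lem:slope}
For all $\eta>0$ and $0<t_a<t_b<1$ there are $t_1<t_2$ in $[t_a,t_b]$ with
\[ \psi(t_2)-\psi(t_1)\le\frac d2(t_2-t_1)(I_{t_1}+\eta). \]
\end{lemma}

\begin{proof}
Let $\mathcal L_t$ be generated by the labels $L^0$ at level $t$ and all the weights in their branch. Define $\mathcal R_t$ likewise. Lemma~\ref{lem:key}(ii) gives
\[ \psi(t_2)-\psi(t_1)\le\frac d2\Big[(t_2-t_1)I_{t_2}+I(\mathcal L_{t_2};\mathcal R_{t_2}\mid\mathcal L_{t_1},\mathcal R_{t_1})\Big]. \]
Divide $[t_a,t_b]$ into $n$ equal parts. Apply Lemma~\ref{lem:diag} with trivial $\G$ and $\eps=\eta(t_b-t_a)/8$. The squared martingale increments in that lemma have total mean at most $1$, so all but $1/\delta$ of the parts are small steps. The increments of $I_t$ sum to at most $I_{t_b}$. Thus, for large $n$, some part has $I_{t_2}-I_{t_1}\le\eta/2$ and last term at most $\eta(t_2-t_1)/2$.
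\end{proof}

\subsection{Markov approximations}
Fix a radius $q$, and let $\omega$ be a forest with degrees at most $d$. Let $S_v$ be the $q$-ball around $v$ in $\omega$, and put $S_f=S_u\cap S_v$ for an edge $f=uv$ of $\omega$. Any finite subtree $S$ embeds in $T$, so $X$ gives a law $\mu$ for its labels.

Let $\mu_\omega$ be the law of labels on $\omega$ with the following properties. Different components are independent, each $S_v$ has law $\mu$, and the two sides of each edge $f$ are conditionally independent given the labels on $S_f$. This law can be built outward from any vertex of each component. Formally it is the product
\[ \prod_v\mu(x_{S_v})\Big/\prod_f\mu(x_{S_f}), \]
and it is a Markov random field of finite range.

If $\omega'$ arises from $\omega$ by deleting finitely many edges, then all but finitely many factors agree. So $d\mu_\omega/d\mu_{\omega'}$ depends on finitely many labels, and
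\[ \KL(\mu_\omega\|\mu_{\omega'})=\Phi(\omega')-\Phi(\omega),\qquad \Phi=\sum_vH(X_{S_v})-\sum_fH(X_{S_f}), \]
where the difference is taken term by term. In particular, these divergences add up under successive deletions. Write $J(f,\omega)=\KL(\mu_{\omega+f}\|\mu_{\omega-f})$.

Let $\psi_q(t)$ be the value of $B^X$ on $\Gamma_t$ truncated to depth less than $q$, so that $\psi_q\to\psi$. The mean of $\Phi$ per vertex under $t$-percolation is $H(X_v)-\psi_q(t)$. Russo's formula and the Mass-Transport Principle give
\begin{equation}\label{eq:russo}
\psi_q'(t)=\frac d2\,\E J(e,\omega).
\end{equation}

\begin{lemma}\label{lem:far}
For every $\eps\in(0,1)$ there are $t\in(1-\eps,1)$, $q\ge1/\eps$ and $r$ with the following property. For $t$-percolation $\omega$, the laws of $(L^r,R^r)$ under $\mu_{\omega+e}$ and $\mu_{\omega-e}$ have expected total variation distance at most $\eps$.
\end{lemma}

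\begin{proof}
Fix $1-\eps<t_a<t_b<1$ and $r$ with $I_{t_b}(r)\le\eps^2/4$. Given $\eta>0$, take $t_1,t_2$ from Lemma~\ref{lem:slope}. Let $J_k(f,\omega)$ be the mutual information, under $\mu$, between the labels at depth less than $k$ in the clusters on the two sides of $f$. Choose $k$ with $\E J_k\ge I_{t_1}-\eta$ at level $t_1$, and hence at all higher levels. For large $q>r+k$, formula \eqref{eq:russo} and the mean value theorem give $t\in[t_1,t_2]$ with $\E J\le I_{t_1}+2\eta$. Thus $J\ge J_k$ and $\E(J-J_k)\le3\eta$.

We look only at the clusters of the two endpoints of $e$. Let $D$ be the set of their vertices of depth at most $r+k$. Obtain $\omega^\circ$ by deleting $e$ and all edges that meet a vertex of depth less than $r$. Starting from $\omega_1\in\{\omega+e,\omega-e\}$, delete these edges one at a time. Then $\KL(\mu_{\omega_1}\|\mu_{\omega^\circ})$ is the sum of the corresponding values of $J$. On $D$, both measures have the marginal $\mu$ on each component. By the chain rule, the divergence of their marginals on $D$ is at least the sum of the corresponding values of $J_k$.

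The intermediate configurations differ from $\omega$ within a bounded set. So their laws have density at most $C$ with respect to $t$-percolation, where $C$ depends only on $d,r,t_a,t_b$. It follows that the conditional laws given the labels on $D$ have expected divergence at most $C\eta$.

Under $\mu_{\omega^\circ}$, this conditional law reads only labels of depth at least $r$. By Pinsker's inequality, up to an error $\sqrt{C\eta}$, both laws of $(L^r,R^r)$ arise by applying this same kernel to their marginals on $D$. Those marginals are at expected distance at most $\sqrt{I_t(r)/2}\le\eps/2$. Take $\eta$ small.
\end{proof}

\subsection{Rewiring}

\begin{theorem}\label{thm:suf}
If $I_t(r)\to0$ for every $t<1$, then $X$ is local.
\end{theorem}

\begin{proof}
Take $t,q,r$ from Lemma~\ref{lem:far}. Consider the biregular tree whose nodes are alternately \emph{vertices} of degree $d$ and \emph{gadgets} of degree $4$. Each gadget independently picks, uniformly at random, two different ways of splitting its four neighbors into two pairs. These are its two \emph{states}. It declares each of the four resulting pairs open with probability $t$.

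A choice of states gives a forest of $d$-regular trees on the vertices, with an open subforest $\omega$. Choose the states by fair coins and the labels from $\mu_\omega$. Call the resulting law $\Pi$.

We \emph{update} a gadget as follows. Remove its edges, and call a vertex \emph{near} if its distance from the gadget's four neighbors in the remaining open forest is less than $r$. Let $p_0$ and $p_1$ be the densities of the laws of the other labels in the two states, relative to their law with the gadget removed. From state $i$, switch with probability $\min(1,p_{1-i}/p_i)$. After a switch, resample the near labels from their conditional law in the new state.

This Metropolis update preserves $\Pi$, and it reads and changes only a bounded neighborhood. The probability that it fails to switch is the expected total variation distance between the two laws. Each state differs from the removed gadget by at most two edges, so this is at most $4\eps$ by Lemma~\ref{lem:far}.

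Update every gadget once, at an independent uniform time. Almost surely there is no infinite chain of nearby gadgets with decreasing times. So the outcome near any vertex is determined by finitely many updates, and the final configuration has law $\Pi$.

Let $T$ be the component of a fixed vertex $o$ in the forest given by the states \emph{opposite} to the initial ones, closed pairs included. We claim that the final labels on $T$ form a factor of IID. Each edge of $T$ belongs to a gadget. The two other neighbors of this gadget, with everything behind them, form a piece hanging from that edge. The gadget data in these pieces are IID and symmetric under reversing the edge, so they can be generated from seeds on the edges of $T$. Seeds on edges can in turn be generated from seeds on vertices.

Each component of the initial forest either lies in one hanging piece or contains exactly one vertex of $T$. The initial labels on different components are independent. They can therefore be generated from the seed of the corresponding edge or vertex. The updates are equivariant, which proves the claim.

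Fix a radius $k\le q$. With probability $1-O_k(\eps)$, all gadgets near $o$ switch and all their pairs are open. The $k$-ball in $T$ is then the $k$-ball in the final open forest. Under $\Pi$, given that forest, this ball has law $\mu$. So our factor of IID is within total variation $O_k(\eps)$ of $X$ on the $k$-ball. Let $\eps\to0$.
\end{proof}

Proposition~\ref{prop:tower} and Theorems~\ref{thm:nec} and~\ref{thm:suf} prove Theorem~\ref{thm:main} and the first statement of Theorem~\ref{thm:comp}.

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of the second statement of Theorem~\ref{thm:comp}]
Let $\varphi^*$ be the supremum. We have shown that the local processes are exactly the $X$-marginals of the laws in $\mathcal K$. Hence $\varphi^*=\max_{\mathcal K}\E\varphi$.

Block factors that use finitely many fair bits at each vertex are weakly dense among local processes. We can list them and compute their values exactly. This gives lower bounds converging to $\varphi^*$.

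For upper bounds, note that $\mathcal K$ is a set of laws of countably many finite-valued variables. It is defined by conditions (a)--(c) of Proposition~\ref{prop:tower} and by invariance, which is a computable list of linear conditions on cylinder probabilities. Each condition involves a continuous function of the law, which can be uniformly approximated to any accuracy by computable functions of finitely many cylinder probabilities.

Let $y>\varphi^*$ be rational. By compactness, finitely many of these conditions are already inconsistent with $\E\varphi\ge y$, even when a small positive error is allowed. A search over a finite net of marginals verifies this. So we can list the rationals above $\varphi^*$. Run both searches until the two bounds are within $\eps$, and output the best block factor found.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $\Sigma=\{0,1\}$ and $\varphi=X_v-\frac12\sum_{u\sim v}X_uX_v$. For an independent set, $\E\varphi$ is its density. Given any block factor, consider the edges with two occupied endpoints and remove from each the endpoint with the smaller value of a fresh seed. What remains is an independent set of density at least $\E\varphi$, and it is a block factor whose radius is larger by at most one. Hence $\varphi^*=\alpha_d$, and Theorem~\ref{thm:comp} applies.
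\end{proof}

\section{Appendix}

\subsection*{Information densities}
Let $\phi(w)=(1+w)\log(1+w)-w$ for $w\ge-1$. If $P$ has density $\Lambda$ with respect to $Q$, then $\KL(P\|Q)=\E_Q\phi(\Lambda-1)$. From $\phi''(w)=1/(1+w)$ we get
\begin{equation}\label{eq:phi}
w^2\le2\Theta\phi(w)\ \ (w\le\Theta-1),\qquad \phi(x+y)\le2x^2+2\phi(y)\ \ (y\ge0),
\end{equation}
for $\Theta\ge1$. Also $\phi(\Lambda-1)$ is bounded below for $\Lambda\le1/e$, and is comparable to $\Lambda\log\Lambda$ for $\Lambda\ge e$. So for $u\ge1$,
\begin{equation}\label{eq:tails}
P(\log\Lambda<-u)\le Ce^{-u}\,\KL(P\|Q),\qquad \E_P[\log\Lambda;\log\Lambda>1]\le C\,\KL(P\|Q).
\end{equation}
The \emph{information density} $i(S;S')$ is $\log\Lambda$ when $P$ is the joint law of $S$ and $S'$ and $Q$ is the product of their laws, both conditional on the environment. Conditional information densities are defined in the same way.

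\begin{lemma}\label{lem:tail}
Suppose that $S_1,\dots,S_k$ have finite total correlation given $\G$. Let $\G\subset\mathcal A^r_i\subset\sigma(S_i,\G)$ decrease to $\mathcal A_i$ as $r\to\infty$. Then $\bigvee_i\mathcal A_i^r$ decreases to $\bigvee_i\mathcal A_i$, and $I(\mathcal A^r_1;\mathcal A^r_2\mid\G)\to I(\mathcal A_1;\mathcal A_2\mid\G)$.
\end{lemma}

\begin{proof}
Under the measure that makes the $S_i$ conditionally independent, the first claim follows from reverse martingale convergence for products $\prod_ig_i(S_i,\G)$. The true law is absolutely continuous with respect to this measure, so the claim transfers. The second claim is reverse martingale convergence in $L\log L$ for the density.
\end{proof}

\subsection*{Losing information on both sides at once}

\begin{lemma}\label{lem:diag}
Suppose that $I(L;R\mid\G)<\infty$, and let $\eps>0$. There are a finite-valued function $\tau$ and a number $\delta>0$ with the following property. Take any decreasing sequences $\G\subset\mathcal L_j\subset\sigma(L,\G)$ and $\G\subset\mathcal R_j\subset\sigma(R,\G)$. Let $m_j$ be the conditional law of $\tau(L)$ given $\mathcal L_j$. Call step $j$ \emph{small} if $\E[|m_j-m_{j+1}|^2\mid\G]\le\delta$ almost surely. Then
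\[ \sum_{j\text{ small}}I(\mathcal L_j;\mathcal R_j\mid\mathcal L_{j+1},\mathcal R_{j+1})\le\eps . \]
\end{lemma}

\begin{proof}
Keep the set of small steps fixed, and write $S(P')$ for the sum computed under a law $P'$. The chain rule gives $S(P')\le I_{P'}(L;R\mid\G)$. Conditioning on a bit $J$ changes the $j$-th term by at most $I(J;\mathcal L_j,\mathcal R_j\mid\mathcal L_{j+1},\mathcal R_{j+1})$. So it changes the whole sum by at most $H(J)$.

Let $P$ be the true law, $Q$ its conditionally independent version, and $W=dP/dQ$. By martingale convergence we can approximate $W$ in $L^1(Q)$ by a density $W_0$ that depends only on $\G$ and on finite-valued functions $\tau(L)$, $\tau'(R)$. We may take $W_0$ to lie between two positive constants. Let $P_0=W_0Q$ and $\eta=\E_Q(W-W_0)_+$.

The laws $P$ and $P_0$ are mixtures with a common component of weight $1-\eta$. Conditioning on the component in each mixture gives
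\[ S(P)\le S(P_0)+2H(\eta,1-\eta)+\E_Q\big[(W-W_0)_+\log^+W\big]+\eta\log(1/\eta). \]
The last two terms bound the contribution of the remaining component of $P$ by its divergence from $Q$. Since $W\log^+W$ is integrable, we can choose $W_0$ so that the last three terms sum to at most $\eps/2$.

Let $m'_j$ be the conditional law of $\tau'(R)$ given $\mathcal R_j$. The density of $P_0$ on $\mathcal L_j\vee\mathcal R_k$ is a bilinear function $w(m_j,m'_k)$ that lies between the same constants. The $j$-th term of $S(P_0)$ is the mixed second difference of $\E_Q[w\log w]$ in its two indices. Under $Q$ and given $\G$, the reverse martingales $m$ and $m'$ are independent. A second-order Taylor expansion in each argument bounds this term by
\[ C\,\E\Big[\E\big(|m_j-m_{j+1}|^2\mid\G\big)\,\E\big(|m'_j-m'_{j+1}|^2\mid\G\big)\Big]. \]
Summing over the small steps gives $S(P_0)\le C\delta$, where $C$ depends only on $W_0$. Take $\delta=\eps/(2C)$.
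\end{proof}

\begin{thebibliography}{99}
\bibitem{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy, Typicality and entropy of processes on infinite trees, arXiv:2102.02653.
\bibitem{BS} \'A. Backhausz and B. Szegedy, On large girth regular graphs and random processes on trees, arXiv:1406.4420.
\bibitem{BSV} \'A. Backhausz, B. Szegedy and B. Vir\'ag, Ramanujan graphings and correlation decay in local algorithms, arXiv:1305.6784.
\bibitem{Bo} B. Bollob\'as, The independence ratio of regular graphs, \emph{Proc. Amer. Math. Soc.} 83 (1981).
\bibitem{Bowen} L. Bowen, Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula, \emph{Ergodic Theory Dynam. Systems} 30 (2010).
\bibitem{CHV} E. Cs\'oka, V. Harangi and B. Vir\'ag, Entropy and expansion, arXiv:1811.09560.
\bibitem{Ef} C. Efthymiou, A simple algorithm for sampling colorings of $G(n,d/n)$ up to the Gibbs uniqueness threshold, \emph{SIAM J. Comput.} 45 (2016).
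\bibitem{EKPS} W. Evans, C. Kenyon, Y. Peres and L. Schulman, Broadcasting on trees and the Ising model, \emph{Ann. Appl. Probab.} 10 (2000).
\bibitem{FO} N. Friedman and D. Ornstein, On isomorphism of weak Bernoulli transformations, \emph{Adv. Math.} 5 (1970).
\bibitem{GZ} A. Galanis and X. Zhang, Sampling colourings of $G(n,d/n)$ down to non-reconstruction, arXiv:2611.40185.
\bibitem{GS} D. Gamarnik and M. Sudan, Limits of local algorithms over sparse random graphs, \emph{Ann. Probab.} 45 (2017).
\bibitem{HS} B. Huang and M. Sellke, Tight Lipschitz hardness for optimizing mean field spin glasses, \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{KYMP} S. Kumar, A. Young, N. Macris and H. Pfister, Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels, \emph{IEEE Trans. Inform. Theory} 60 (2014).
\bibitem{Ly} R. Lyons, Factors of IID on trees, arXiv:1401.4197.
\bibitem{MM} M. M\'ezard and A. Montanari, \emph{Information, Physics, and Computation}, Oxford University Press, 2009.
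\bibitem{NSZ} D. Nam, A. Sly and L. Zhang, Ising model on trees and factors of IID, \emph{Comm. Math. Phys.} 389 (2022).
\bibitem{OAI} OpenAI, The sharp factor-of-IID threshold for the free Ising model on regular trees, preprint, 2026, github.com/openai/math.
\bibitem{RV} M. Rahman and B. Vir\'ag, Local algorithms for independent sets are half-optimal, \emph{Ann. Probab.} 45 (2017).
\end{thebibliography}

\end{document}
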